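\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\om}{\omega}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\sub}{\subseteq}
\newcommand{\setm}{\setminus}
\newcommand{\ov}{\overline}
\newcommand{\ncal}{{\mathcal N}}
\newcommand{\bcal}{{\mathcal B}}
\newcommand{\dcal}{{\mathcal D}}
\newcommand{\pcal}{{\mathcal P}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pf}{\noindent {\bf Proof}. }
\newcommand{\step}[1]{\vspace{2mm}\noindent {\bf #1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

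\title{On pcf topologies of length $<\omega_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shelah's bound $2^{\aleph_\om}<\aleph_{\om_4}$ for a strong limit
$\aleph_\om$ follows from a few properties of the topology that the pcf
operator induces on an ordinal $\theta+1$. We prove that these properties
give no better bound. In a cardinal-preserving generic extension of $L$,
for every infinite $\theta<\om_4$ there is a countably tight compact
Hausdorff topology on $\theta+1$ with transitive generators, in which $\om$
is dense and every ordinal of uncountable cofinality is the maximum of the
closure of one of its clubs. This was previously known to be consistent for
$\theta<\om_3$.
\end{abstract}

\keywords{pcf structure, compact scattered space, side conditions, walks on
ordinals}

\maketitle

\section{Introduction}

Let $\theta$ be an infinite ordinal. We call a compact Hausdorff topology on
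$\theta+1$ a {\em pcf topology} if it has the following properties.

\begin{enumerate}[({A}1)]
\item Every initial segment is open. Hence every non-empty closed set has a
largest element.
\item The set $\om$ is dense.
\item If $x\in\cl(Y)$, then $x\in\cl(Y_0)$ for some countable $Y_0\sub Y$.
\item Every $x\le\theta$ of uncountable cofinality has a club subset $C$
with $\max\cl(C)=x$.
\item There are clopen sets $U(x)$ for $x\le\theta$ such that $\max U(x)=x$,
and $U(y)\sub U(x)$ whenever $y\in U(x)$.
\end{enumerate}

If $\aleph_\om$ is a strong limit and $2^{\aleph_\om}=\aleph_{\theta+1}$,
then $\operatorname{pcf}\{\aleph_{n+1}:n<\om\}=\{\aleph_{\xi+1}:\xi\le
\theta\}$, and the pcf operator induces such a topology on $\theta+1$.
Property (A3) is the localization theorem, and (A5) is the existence of
transitive generators. By means of club guessing, Shelah showed that (A1),
(A3) and (A4) imply $\theta<\om_4$ (see \cite{sh}, \cite{bm} or \cite{je}).

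Jech and Shelah \cite{js} raised the possibility that a closer study of this
structure could replace $\om_4$ by $\om_3$, $\om_2$ or $\om_1$, and they
showed that the corresponding structure on $\om_1$ exists. Ruyle \cite{ru}
obtained a consistent example with $\theta=\om_2$, and Er-Rhaimini and
Veli\v{c}kovi\'c \cite{rv} reached every ordinal below $\om_3$. To our
knowledge, no example with $\theta\ge\om_3$ was known, so the improvement
to $\om_3$ had not been excluded. For background on the problem of which
pcf structures can exist, see \cite{fo} and \cite{ba}.

In Theorem \ref{main} we show that, consistently, $\theta+1$ carries a pcf
topology for every infinite $\theta<\om_4$. So $\om_4$ is the best bound
that can be derived from (A1)--(A5). The result concerns these axioms, and
says nothing about the actual value of $2^{\aleph_\om}$. Moreover, the lists
of axioms in the literature vary. The structures of \cite{rv} have the
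further property that the closure of every interval is an interval. That
property plays no part in the club guessing argument, and we do not obtain
it.

Our plan comes from the work of Mart\'{\i}nez and Soukup \cite{ms} on
cardinal sequences. They force a single partial order with finite infima, a
skeleton, and then reach all lengths below the next cardinal without further
forcing, by spreading the skeleton along a club and filling the gaps
inductively. We use the following kind of skeleton, which is a variant of
the posets of Baumgartner and Shelah \cite{bs}.

\begin{definition}\label{poset}
A partial order $\preceq$ on $\theta+1$ is a {\em pcf poset} if it satisfies
the following conditions.
\begin{enumerate}
\item $x\preceq y$ implies $x\le y$, and $x\preceq\theta$ for every $x$.
\item Any two points $x,y$ have a finite set $F$ of common lower bounds such
that every common lower bound of $x,y$ is below a member of $F$.
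\item If $k<\om$ and $z_1,\dots,z_k\prec z$, then there is an $n<\om$ with
$n\preceq z$ and $n\not\preceq z_1,\dots,z_k$.
\item If $\cf(x)>\om$, then $\{s:s\prec x\}$ contains a club of $x$.
\end{enumerate}
\end{definition}

The next proposition is standard. Its last part is Shelah's proof of
localization.

\begin{proposition}\label{top}
If there is a pcf poset on $\theta+1$, then there is a pcf topology on
$\theta+1$.
\end{proposition}

\pf Declare the sets $U(z)=\{s:s\preceq z\}$ to be clopen. By (2), the sets
$U(z)\setm(U(z_1)\cup\dots\cup U(z_k))$ with $z_i\prec z$ form a base at
$z$, and induction on $z$ shows that $U(z)$ is compact. So the space is
compact Hausdorff, and (A1), (A2), (A4) and (A5) follow at once.

For (A3), let $z\in\cl(Y)$, where we may assume $Y\sub U(z)$. Take a
countable $Y_0\sub Y$ such that every integer below a point of $Y$ is below
a point of $Y_0$. If $z\notin\cl(Y_0)$, then $Y_0$ is contained in a set
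$W=U(z_1)\cup\dots\cup U(z_k)$ with $z_i\prec z$. For $y\in Y$ we then have
$y\in\cl(U(y)\cap\om)\sub W$. Hence $z\in W$, which is impossible.
$\square$

\vspace{2mm}
The skeletons of \cite{ms} are added by c.c.c. forcing. We must also add
$\om_3$ many clubs, so we use Todor\v{c}evi\'c's method of models as side
conditions. Clubs of $\om_2$ were added with finite conditions by Friedman
\cite{fr} and Mitchell \cite{mi}. The use of a square sequence to add
$\om_3$ such clubs at once is due to Mitchell (see also \cite{gk}), and our
condition (P3) is a form of his fences. The new task is to keep the infima
finite while the clubs are added. The strips and blocks defined below serve
this purpose.

\section{A consistency result for all lengths below $\om_4$}

Our main result is the following.

\begin{theorem}\label{main}
If $V=L$, then in some cardinal-preserving generic extension, for every
infinite ordinal $\theta$, there is a pcf topology on $\theta+1$ if and only
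if $\theta<\om_4$.
\end{theorem}

By Shelah's bound and Proposition \ref{top}, it is a consequence of the next
two theorems.

\begin{theorem}\label{force}
If $V=L$, then some cardinal-preserving generic extension contains a pcf
poset on $\om_3+1$.
\end{theorem}

\begin{theorem}\label{lift}
If there is a pcf poset on $\om_3+1$, then there is one on $\theta+1$ for
every infinite $\theta<\om_4$.
\end{theorem}

Theorem \ref{force} is proved in Sections 3 and 4.

\vspace{2mm}
\noindent {\bf Proof of Theorem \ref{lift}}. Call a closed set $Y$ of
ordinals a {\em piece} if $\otp(Y)\le\om_3+1$ and every $x\in Y$ of
uncountable cofinality is a limit point of $Y$. By induction on $b<\om_4$,
every interval $(a,b]$ can be partitioned into pieces. If $b$ is a
successor, use $\{b\}$ and a partition of $(a,b-1]$. If $b$ is a limit,
choose an increasing continuous sequence
$\langle b_\xi:\xi\le\cf(b)\rangle$ from $a$ to $b$ in which every
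$b_{\xi+1}$ is a successor. Then use the piece $\{b_\xi:0<\xi\le\cf(b)\}$
and partitions of the intervals $(b_\xi,b_{\xi+1}-1]$.

Partition $[\om,\theta]$ into pieces, one of which is $\{\om\}$. By
conditions (2) and (3), distinct points of the given poset have distinct
sets of integers below them, so $2^\om\ge\om_3$. Hence we can assign
pairwise almost disjoint infinite sets $a_Y$ of even integers to the pieces
$Y$. Copy onto $a_Y\cup Y$, by the increasing enumeration, the restriction
of the given poset to $\om+\otp(Y)$. Here we may assume that distinct
integers are incomparable, since deleting the relations between integers
preserves (1)--(4), provided that we first keep only those integers which
have no predecessor, as follows. If the integers of the given poset are not
already pairwise incomparable, replace the order between integers by
equality and keep all other relations. An integer had only finitely many
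predecessors, so (2) still holds. So does (3), because the sets $U(z_i)$
have not grown, and only the sets $U(n)$ with $n<\om$ have changed.

Take the union of these copies, and put every point of $\theta+1$ below
$\theta$. Conditions (1) and (4) are clear. Two points other than $\theta$
in distinct pieces $Y,Y'$ have all their common lower bounds in the finite
set $a_Y\cap a_{Y'}$, so (2) holds. Condition (3) is inherited for
$z<\theta$, and for $z=\theta$ it is witnessed by an odd integer. $\square$

\section{Walks and elementary submodels}

From now on we assume $V=L$. Fix a $\square_{\om_2}$-sequence $\vec C$. So,
for each limit $\eta<\om_3$, $C_\eta$ is a club of $\eta$ of order type
$o(\eta)\le\om_2$. We write $s\lhd\eta$ if $s<\eta$ is a limit point of
$C_\eta$, and in this case $C_s=C_\eta\cap s$. Let $C_\eta(i)$ be the $i$-th
element of $C_\eta$, and put $C_\eta(o(\eta))=\eta$ and
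$C_{\xi+1}=\{\xi\}$. Fix also a $\square_{\om_1}$-sequence
$\vec c=\langle c_\nu:\nu<\om_2\text{ limit}\rangle$. The words ``closed''
and ``closure'' now refer to the order topology.

For $\xi\le\eta$, the {\em walk} from $\eta$ to $\xi$ starts at $\eta$ and
steps from $\zeta$ to $\min(C_\zeta\setm\xi)$ until it reaches $\xi$. Its
set of terms is $\Tr(\xi,\eta)$. For a limit $\ga\le\eta$, let
$\ell(\ga,\eta)$ be the first term $\zeta$ of the walk from $\eta$ to $\ga$
with $\ga\unlhd\zeta$. Let $\lambda(\ga,\eta)<\ga$ be the maximum of
$\sup(C_\zeta\cap\ga)$ over the earlier terms, or $0$ if there are none. If
$\lambda(\ga,\eta)<\xi\le\ga$, then the walks from $\eta$ to $\xi$ and to
$\ga$ agree up to and including $\ell(\ga,\eta)$.

We use Todor\v{c}evi\'c's function $\rho$, defined by $\rho(\xi,\xi)=0$ and
$$\rho(\xi,\eta)=\max\{\otp(C_\eta\cap\xi),\ \rho(\xi,\min(C_\eta\setm\xi)),
\ \rho(\zeta,\xi):\zeta\in C_\eta\cap[\xi^*,\xi)\},$$
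where $\xi^*$ is the largest limit point of $C_\eta$ that is $\le\xi$, or
$0$ if there is none. For $\al<\om_2$ put
$$X_\al(\eta)=\{\xi<\eta:\rho(\xi,\eta)<\al\}.$$
By \cite[Chapter 7]{to}, we have $|X_\al(\eta)|\le\om_1$, and for
$\xi\le\zeta\le\eta$,
$$\rho(\xi,\eta)\le\max\{\rho(\xi,\zeta),\rho(\zeta,\eta)\},\qquad
\rho(\xi,\zeta)\le\max\{\rho(\xi,\eta),\rho(\zeta,\eta)\}.$$

\begin{lemma}\label{rho}
\begin{enumerate}[(a)]
\item If $\xi\in X_\al(\eta)$, then $X_\al(\xi)=X_\al(\eta)\cap\xi$ and
$\Tr(\xi,\eta)\sub X_\al(\eta)\cup\{\eta\}$.
\item If $s\lhd\eta$, then $X_\al(s)=X_\al(\eta)\cap s$ and
$X_{o(s)}(s)=X_{o(s)}(\eta)$.
\item If $X_\al(\eta)\cap\ga$ is unbounded in the limit ordinal $\ga$, then
$\rho(\ell(\ga,\eta),\eta)<\al$, $X_\al(\eta)\cap\ga=X_\al(\ga)$ and
$o(\ga)\le\al$.
\item If $s\lhd\de$, $o(s)$ is a limit of limit ordinals and
$\de\in X_{o(s)}(\eta)\cup\{\eta\}$, then $\de=\ell(s,\eta)$.
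\end{enumerate}
\end{lemma}

\pf The first part of (a) follows from the two inequalities. Suppose that
$\eta'=\min(C_\eta\setm\xi)>\xi$. Then $\rho(\xi,\eta')\le\rho(\xi,\eta)$.
Also $\rho(\eta',\eta)\le\rho(\xi,\eta)$, because
$C_\eta\cap\eta'=C_\eta\cap\xi$ and
$\rho(\zeta,\eta')\le\max\{\rho(\zeta,\xi),\rho(\xi,\eta')\}$ for
$\zeta<\xi$. The second part follows by induction. Part (b) is immediate
from the definition. For (c), apply (a) to a member of
$X_\al(\eta)\cap(\lambda(\ga,\eta),\ga)$, and then use (b).

For (d), put $Y=X_{o(s)}(\eta)\cup\{\eta\}$. Then $Y\cap\de=X_{o(s)}(s)$.
This set is unbounded in $s$, since it contains every $\zeta\lhd s$. So
$s\notin Y$ and $\de=\min(Y\setm s)$. By (c), $\ell(s,\eta)\in Y$. Hence
$s\lhd\ell(s,\eta)$, and the same computation gives
$\ell(s,\eta)=\min(Y\setm s)$. $\square$

\vspace{2mm}
Let $\mathfrak A=\langle L_{\om_3},\in,\vec C,\vec c\,\rangle$. For
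$M\prec\mathfrak A$ put $\nu_M=\sup(M\cap\om_2)$ and
$\ga_M=\sup(M\cap\om_3)$, and let $\ov M$ be the closure of $M\cap\om_3$.
For $\xi<\ga_M$, let $M(\xi)$ be the least ordinal of $M$ that is $\ge\xi$.
If $M$ is countable, put $j_M=M\cap\om_1$.

\begin{definition}
A {\em model} is an $M\prec\mathfrak A$ of size at most $\om_1$ such that:
\begin{enumerate}
\item $o(\ga_M)=\nu_M$, and $C_{\ga_M}(i)\in M$ for all $i\in M\cap\om_2$;
\item if $M$ is countable, then $c_{\nu_M}\sub M$ and
$\otp(c_{\nu_M})=j_M$;
\item if $M$ is uncountable, then $[M]^\om\sub M$.
\end{enumerate}
We say that $M\prec\mathfrak A$ is {\em large} if $|M|=\om_2$ and
$[M]^{\om_1}\sub M$. In that case $M\cap\om_3$ is an ordinal.
\end{definition}

Fix a sufficiently large regular $\chi$. Every $a\in H(\chi)$ belongs to
some $M^*\prec H(\chi)$ such that $M^*\cap L_{\om_3}$ is large, is an
uncountable model, or is a countable model, as we please. To see this,
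choose $H_2,H_1,H_0\prec H(\chi)$ of sizes $\om_2,\om_1,\om$, each
containing $a$, $\mathfrak A$ and the previous ones, with
$[H_2]^{\om_1}\sub H_2$ and $[H_1]^\om\sub H_1$. Take $H_2$, $H_1\cap H_2$
or $H_0\cap H_1\cap H_2$. Conditions (1) and (2) follow from coherence with
$C_{H_2\cap\om_3}$ and $c_{H_1\cap\om_2}$.

We shall use the following consequences of coherence and elementarity
without comment. Let $M$ be a model and let $\ga\in\ov M$ be a limit
ordinal.
\begin{itemize}
\item $\ga\unlhd M(\ga)$, unless $\ga=\ga_M$.
\item If $\xi\in M\cap\ga$, then $C_\ga\cap\xi$ and $\min(C_\ga\setm\xi)$
belong to $M$.
\item $o(\ga)\in\ov M$, and for $i\le o(\ga)$ we have $C_\ga(i)\in M$ iff
$i\in M$.
\item $M(C_\ga(i))=C_\ga(M(i))$ for $i<o(\ga)$.
\item If $M$ is countable and $\nu<\om_2$ is a limit point of $M$, then
$c_\nu\sub M$ and $\otp(c_\nu)\le j_M$, with equality iff $\nu\notin M$.
\item If $M$ is uncountable, then $M\cap\om_3=X_{\nu_M}(\ga_M)$.
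\end{itemize}

For countable models $N,N'$ put $\si(N,N')=\sup(N\cap N'\cap\om_2)$ and
$\tau(N,N')=\sup(N\cap N'\cap\om_3)$.

\begin{lemma}\label{two}
Let $N,N'$ be countable models, $\si=\si(N,N')$ and $\tau=\tau(N,N')$.
\begin{enumerate}[(a)]
\item $\ov N\cap\ov{N'}$ is the closure of $N\cap N'\cap\om_3$. The map
$s\mapsto N(s)$ takes finitely many values on $\ov{N'}\setm\tau$ and on
$\ov{N'}\cap[\si,\om_2)$.
\item If $j_N\le j_{N'}$, then $N\cap\si\sub N'$ and
$N\cap\ov{N'}\sub N'$.
\item If $j_N<j_{N'}$, then $N\cap N'\cap\om_3\in N'$, and so
$\ov N\cap\ov{N'}\sub N'$.
\item Let $\ep\in N'\setm N$ have cofinality $\om_1$, and suppose that
$t=\sup(N'\cap\ep)$ belongs to $\ov N\setm\{\tau\}$. Then $o(t)=\si$, and
$\ep\lhd\xi$ for some $\xi\in N\cap N'$ of cofinality $\om_2$.
\end{enumerate}
\end{lemma}

\pf (a) If $\ga\in\ov N\cap\ov{N'}$ is not in $N\cap N'$, then it has
cofinality $\om$ and is a limit point of both models. So is $o(\ga)$, and
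therefore $\{C_\ga(i):i\in c_{o(\ga)}\}$ is a cofinal subset of $\ga$
contained in $N\cap N'$. Infinitely many values of $N(s)$ would yield a
common limit point above $\tau$, or in $(\si,\om_2)$, respectively.

(b) Let $f_\xi:\om_1\to\xi+1$ for $\xi<\om_2$, and $e_\xi:\om_2\to\xi+1$ for
$\xi<\om_3$, be the $<_L$-least surjections. Then
$N\cap\si=\bigcup\{f_\xi[j_N]:\xi\in c_\si\}\sub N'$. If
$s\in\ov{N'}\setm N'$, then $\otp(c_{o(s)})=j_{N'}\notin N$, so
$s\notin N$.

(c) Both $c_\si$ and $c_{o(\tau)}$ have order type at most $j_N$, so
$\si,\tau\in N'$. The formula in (b) gives $N\cap\si\in N'$. Finally,
$N\cap N'\cap\om_3=\bigcup\{e_{C_\tau(i)}[N\cap\si]:i\in c_{o(\tau)}\}$.

(d) By (a), $t$ is a limit point of $N\cap N'$ and $t<\tau$. Since
$t\notin N'$, (c) gives $j_{N'}\le j_N$. Pick $\zeta\in N\cap N'$ above $t$,
and hence above $\ep$. As $\lambda(\ep,\zeta)\in N'$, it is below $t$. So
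$\xi=\ell(\ep,\zeta)$ lies on the walk from $\zeta$ to a member of
$N\cap N'\cap t$. Thus $\xi\in N\cap N'$, $\ep\lhd\xi$ and $o(\ep)\notin N$.
We have $o(t)\le\si$ and $o(\ep)=N'(o(t))$, so (b) forces $o(t)=\si$. Since
$o(\xi)\in N\cap N'$ exceeds $\si$, it is $\om_2$. $\square$

\begin{lemma}\label{one}
Let $M$ be a model and $\eta<\om_3$.
\begin{enumerate}[(a)]
\item $\bigcup\{\Tr(\xi,\eta):\xi\in M\cap\eta\}\setm M$ is finite. This
also holds for large $M$.
\item For every $\be<\nu_M$, we can split $[0,\be]$ into finitely many
intervals $I$ and choose $\eta_I\in M$ so that
$X_\al(\eta)\cap M=X_\al(\eta_I)\cap M$ for all $\al\in I$.
\end{enumerate}
\end{lemma}

\pf (a) We argue by induction on $\ga\le\eta$ for the walks to points
$\xi\in M\cap\ga$. Only the case where $\ga$ is a limit point of $M$ needs
attention. If $\xi>\lambda(\ga,\eta)$, the walk follows a fixed path to
$\ell(\ga,\eta)$, steps to $\min(C_\ga\setm\xi)\in M$, and then stays in
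$M$. The induction hypothesis covers the other $\xi$.

(b) We use induction on $\be$. Let $Y=X_\be(\eta)\cap M$. If $Y$ is empty,
take $I=[0,\be]$ and $\eta_I=0$. If $Y$ has a maximum $\xi$, take
$\be'=\rho(\xi,\eta)$, $I=(\be',\be]$ and $\eta_I=\xi+1$. Otherwise let
$\ga=\sup Y$. By Lemma \ref{rho}(c), $o(\ga)\le\be$, so $\ga\ne\ga_M$. Take
$\be'=\rho(\ell(\ga,\eta),\eta)$, $I=(\be',\be]$ and $\eta_I=M(\ga)$. In the
last two cases Lemma \ref{rho} shows that $\eta_I$ works and that
$\be'<\be$, and we apply the induction hypothesis to $\be'$. $\square$

\vspace{2mm}
For $0<\al<\om_2$, let $b(\al)<\om_2$ be the least $\be$ such that $L_\be$
contains a map from $\om_1$ onto $\al$. A limit ordinal $s$ is {\em small}
if $o(s)<\om_2$ is a multiple of $\om_1$ and $\otp X_{o(s)}(s)<b(o(s))$.
If $M$ is an uncountable model, then $\otp(M\cap\om_3)<b(\nu_M)$ by
condensation. Hence $\sup(M\cap\de)=C_\de(\nu_M)$ is small for every
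$\de\in M$ of cofinality $\om_2$.

From now on, $\de,\de',\de_1,\de_2$ denote ordinals of cofinality $\om_2$.
We next define the points that a model will put below an ordinal $x$.

\begin{definition}
Let $M$ be a model and $x<\om_3$.
\begin{enumerate}
\item If $x\in M$ and $\cf(x)>|M|$, let $D_M(x)=\{\sup(M\cap x)\}$.
\item If $M$ is countable, $x\in\ga_M\setm M$ and $\cf(x)=\om_2$, let
$D_M(x)$ be the closure of
$$\{s\lhd x: s\text{ is small, }o(s)\in M\text{ and }x\in X_{o(s)}(M(x))\}.$$
In this case we call $D_M(x)$ an {\em $M$-strip}, and we call the members of
the displayed set its {\em basic points}.
\item In all other cases let $D_M(x)=\emptyset$.
\end{enumerate}
\end{definition}

Each $D_M(x)$ is countable and closed. Its members $s$ satisfy $s\lhd x$,
$\cf(s)<\cf(x)$ and $o(s)\in\ov M$. A strip anticipates the points that
smaller models belonging to $M$ may later put below an ordinal outside $M$.
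More precisely:
\begin{equation}\label{absorb}
\begin{gathered}
\text{if $\de\notin M$, $s\lhd\de$ is small, $o(s),\eta\in M$ and
$\de\in X_{o(s)}(\eta)$,}\\
\text{then $M$ is countable and $s$ is a basic point of $D_M(\de)$.}
\end{gathered}
\end{equation}
Indeed, $X_{o(s)}(\eta)\not\sub M$, so $M$ is countable. By elementarity,
$X_{o(s)}(\eta)\cap M(\de)$ is unbounded in $M(\de)$, and Lemma
\ref{rho}(c) applies.

\begin{lemma}\label{strip}
Let $S=D_N(\de)$ be an $N$-strip, and let $N',N''$ be countable models.
\begin{enumerate}[(a)]
\item If $j_N\le j_{N'}$, $S'$ is an $N'$-strip and $s\in S\cap S'$, then
$S\cap(\min S',s]\sub S'$.
\item $S\cap N'$ is an initial segment of $S$ and belongs to $N'$. It is
empty if $j_{N'}\le j_N$.
\item $S\cap(\ov{N'}\setm N')$ is finite.
\item For at most one $\ep\in S\cap N'$ of cofinality $\om_1$ is there a
$t\ne\ep$ of cofinality $\om_1$ with $D_{N''}(t)=D_{N'}(\ep)$.
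\end{enumerate}
\end{lemma}

\pf Put $\si=\si(N,N')$. In (a) we have $o(s)\le\si$. So the basic points
of $S$ in $(\min S',s)$ are basic points of $S'$, and (a) follows.

We prove (b) and (c) together. First let $j_N<j_{N'}$. If
$s\in S\cap\ov{N'}$, then $o(s)\le\si$. By Lemma \ref{two}, $o(s')\in N'$
for all $s'\le s$ in $S$, and hence $s'\in N'$. So $S\cap\ov{N'}=S\cap N'$
is a closed initial segment of $S$. If it is non-empty, it is definable from
its two endpoints and $N\cap N'\cap\om_2$.

Now let $j_{N'}\le j_N$. Suppose that a basic point $s$ of $S$ lies in $N'$,
and put $\al=o(s)\in N\cap N'$. Then
$$h=\otp X_\al(\de)=\otp X_\al(s)\in N'\cap b(\al)\sub N.$$
But $\de$ is the $h$-th element of $X_\al(N(\de))$, so $\de\in N$, a
contradiction. It follows that
\begin{itemize}
\item[$(*)$] if $s_1\in S\cap\ov{N'}$, then no small $s\lhd s_1$ above
$\min S$ belongs to $N'$,
\end{itemize}
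because such an $s$ would have $o(s)\in N'\cap\si\sub N$ and so would be
basic. A point of $S\cap N'$ would be a limit of basic points, which
contradicts $(*)$ by elementarity. This gives (b).

Suppose that $s_0<s<s_1$ lie in $S\cap\ov{N'}$, and let $t=N'(s)$. Then
$s\lhd t\lhd s_1$. As $s$ is small or a limit of small points of $C_t$,
elementarity shows that the small points $\lhd t$ are unbounded in $t$. So
$N'$ contains one above $s_0$, contradicting $(*)$. This gives (c).

(d) Suppose that $\ep_1<\ep_2$ are two such points, with witnesses
$t_1,t_2$, and put $s_i=\sup(N'\cap\ep_i)$. Then $s_1\lhd s_2$, and $s_2$ is
a limit point of both $N'$ and $N''$ which belongs to neither. So
$j_{N'}=j_{N''}$ and $N'\cap o(s_2)=N''\cap o(s_2)$. Hence
$\ep_1=N'(s_1)=N''(s_1)=t_1$, a contradiction. $\square$

\begin{lemma}\label{fin}
Let $M$ be a model and let $N,N'$ be countable models.
\begin{enumerate}[(a)]
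\item If $s\in D_M(\de)$, then $\de\in X_{o(s)}(\eta)\cup\{\eta\}$ and
$\de=\ell(s,\eta)$, where $\eta=M(s)$ if $M$ is countable and $\eta=\ga_M$
otherwise. In particular, $M$ and $s$ determine $\de$.
\item For only finitely many $\de\notin N$ does $D_M(\de)$ meet $\ov N$.
\item For only finitely many $\de\notin N$ is there an
$\ep\in D_M(\de)\cap N'$ of cofinality $\om_1$ with
$\sup(N'\cap\ep)\in\ov N$.
\end{enumerate}
\end{lemma}

\pf (a) By Lemma \ref{rho}(d), it suffices to check that $M(s)=M(\de)$ when
$S=D_M(\de)$ is a strip. Let $\al=o(\min S)$. Then $M\cap X_\al(M(\de))$ is
cofinal in $M\cap\de$, and it is contained in $X_\al(\de)\sub\min S$.

(b) Let $s\in D_M(\de)\cap\ov N$, and let $\eta$ be as in (a). Then
$\de\in\Tr(\xi,\eta)$ for all sufficiently large $\xi\in N\cap(s+1)$. By
Lemma \ref{one}(a), each $\eta$ gives finitely many $\de\notin N$. So we may
assume that $M$ is countable and, by Lemma \ref{two}(a), that $s<\zeta$ for
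some $\zeta\in M\cap N$. We show that then $\de\in N$.

Since $\lambda(\eta,\zeta)\in M\cap\eta$, we may take
$\xi>\lambda(\eta,\zeta)$. The walk from $\zeta$ to $\xi$ lies in $N$. It
passes through $\ell(\eta,\zeta)\unrhd\eta$, and its later terms are those
of the walk from $\eta$ to $\xi$. So $\de\in N$ if $\de\ne\eta$. If
$\de=\eta$, then $o(\eta)=\om_2$, and so $\de=\ell(\eta,\zeta)\in N$.

(c) By (a) and (b), we may assume that $\ep\notin N$ and that
$\sup(N'\cap\ep)\ne\tau(N,N')$. We show that at most one $\de$ remains.
Suppose that $\de_1\ne\de_2$ remain, with witnesses $\ep_1\ne\ep_2$. By
Lemma \ref{two}(d), $\ep_i=C_{\xi_i}(\be)$, where $\xi_i\in N\cap N'$ and
$\be=N'(\si(N,N'))$. Thus $X_\be(\xi_i)=X_\be(\de_i)$. Say $\xi_1<\xi_2$.

Let $\eta_i$ be given by (a) for $\ep_i$, and put $Y_i=X_\be(\eta_i)$. If
$M$ is countable, then $\ep_i$ is a basic point of a strip, so
$\de_i\notin M$ and $Y_i\in M$. If $M$ is uncountable, then $Y_1=Y_2$. In
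both cases $\de_i\in Y_i$. Since $\rho(\xi_1,\xi_2)<\be$, we have
$\xi_1\in X_\be(\de_2)\sub Y_2$. So $Y_1\cap\de_1=Y_2\cap\xi_1$. Moreover
$\de_1\notin Y_2$, because $\de_1\ne\xi_1$ and distinct members $\xi$ of
$Y_2$ have distinct sets $X_\be(\xi)$. Hence $\de_1=\min(Y_1\setm Y_2)$,
which is impossible in both cases. $\square$

\section{A forcing construction of a pcf poset on $\om_3+1$}

We now prove Theorem \ref{force}. Let $\Lambda$ be the set of limit ordinals
in $(\om,\om_3)$. We shall force an order on $\om\cup\Lambda$. Two strips
may have infinite intersection, so we also need auxiliary points to serve as
infima.

Let $\ncal$ be a finite set of models. A {\em tail} of $\ncal$ is a set
$S\cap(\be,\ga)$, where $S$ is an $N$-strip for some $N\in\ncal$, $\ga$ is
a limit point of $S$ and $\be<\ga$. A {\em block} of $\ncal$ is a non-empty
finite union of tails with the same supremum. For a block $B$, we write
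$B\sqsubseteq Y$ if $Y$ contains a non-empty final segment of $B$. By Lemma
\ref{strip}(a), any two blocks with the same supremum are
$\sqsubseteq$-comparable.

Consider quadruples $p=\langle\ncal_p,A_p,E_p,\bcal_p\rangle$ such that:
\begin{enumerate}[(P1)]
\item $\ncal_p$ is a finite set of models and $\bcal_p$ is a finite set of
blocks of $\ncal_p$.
\item $A_p\sub\Lambda$ and $E_p\sub\om\times A_p$ are finite.
\end{enumerate}
Put $D_p(x)=\bigcup\{D_M(x):M\in\ncal_p\}$. The {\em edges} of $p$ are the
members of $E_p$ and the pairs $(s,x)$ with $s\in D_p(x)$. Let $\preceq_p$
be the reflexive transitive closure of the set of edges. Put
$$U_p(x)=\{s:s\preceq_p x\},\quad U_p(Y)=\bigcup_{x\in Y}U_p(x),\quad
T_p=U_p\Big(A_p\cup\bigcup\bcal_p\Big).$$
If $\om\le s\prec_p x$, then $s\lhd x$ and $\cf(s)<\cf(x)$. So $U_p(x)$ is
countable, and it is finite if $\cf(x)\le\om_1$. By Lemma \ref{strip}(c),
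for every block $B$,
\begin{equation}\label{UD}
B\sqsubseteq U_p(\de)\quad\text{iff}\quad B\sqsubseteq D_p(\de).
\end{equation}

Let $P$ consist of those $p$ which also satisfy the following conditions,
for every countable $N\in\ncal_p$.
\begin{enumerate}[(P1)]
\setcounter{enumi}{2}
\item If $\de\in N$ and $s\preceq_p\de$, then $N(s)\preceq_p\de$.
\item If $\de\ne\de'$ are in $N$ and $s\preceq_p\de,\de'$, then
$s\preceq_p N(s)$.
\item If $B\in\bcal_p$, and $Y$ is a member of $\bcal_p$ or a set
$U_p(\de)$ with $\de<\om_3$, then $B\sqsubseteq Y$ implies $B\sub Y$.
\end{enumerate}
We put $q\le p$ if each coordinate of $q$ includes that of $p$ and the
following two conditions hold.
\begin{enumerate}[(O1)]
\item If $x,x'\in T_p$ and $s\preceq_q x,x'$, then there is a
$z\preceq_p x,x'$ with $s\preceq_q z$.
\item If $x,\ga\in A_p$, $s\preceq_q x$ and $\om\le s\le\ga$, then there is
a $z\preceq_p x$ with $s\le z\le\ga$.
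\end{enumerate}
This defines a partial order $\pcal=\langle P,\le\rangle$, with
$P\sub L_{\om_3}$. Condition (O1) preserves infima, and (O2) will make the
sets of predecessors closed. Taking $s=x$ in (O1) shows that $\preceq_q$
and $\preceq_p$ agree on $T_p$.

\begin{lemma}\label{basic}
Let $p\in P$. In (a)--(c), let $M$ be large or a member of $\ncal_p$, and
let $s\preceq_p x\in M$.
\begin{enumerate}[(a)]
\item If $\cf(x)\le\om_1$, then $s\preceq_p M(s)\preceq_p x$, and $s\in M$
if $M$ is uncountable. This uses only (P1) and (P2).
\item $M(s)\preceq_p x$.
\item If also $s\preceq_p x'\in M\setm\{x\}$, then $s\preceq_p M(s)$.
\item Let $N,N'\in\ncal_p$ be countable and $\de\in N\cap N'$. If
$i\in\ov{N'}\setm N$ and $\si(N,N')\le i<\om_2$, then
$C_\de(N(i))\preceq_p\de$.
\item If $Y$ is a subset of a strip, then $D_p(t)$ meets $U_p(Y)$ for only
finitely many $t\notin Y$ of cofinality $\om_1$.
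\end{enumerate}
\end{lemma}

\pf In (a)--(c) we may assume $s\notin M$, so $s\lhd x$. Then $M$ is not
large. If $M$ is uncountable, then $\cf(x)=\om_2$ and $M(s)=x$, and we are
done. Let $M$ be countable. In (a), $s=\sup(N\cap x)$ for a countable $N$,
so $s$ is the $j_N$-th point of the $<_L$-least club of $x$ of order type
$\om_1$. As $s\notin M$, we get $M(s)=x$. Parts (b) and (c) follow from (a),
(P3) and (P4).

(d) By Lemma \ref{two}(a), we can take a counterexample for which
$\zeta=N(i)$ is maximal, allowing $N$ and $N'$ to be interchanged. Then
$\si(N,N')<\zeta<\om_2$, so $\zeta\notin\ov{N'}$. By maximality,
$y=C_\de(N'(\zeta))\preceq_p\de$. Hence $s=\sup(N'\cap y)\preceq_p\de$, and
$i\le o(s)<\zeta$. By (P3), $C_\de(\zeta)=N(s)\preceq_p\de$, a
contradiction.

Part (e) follows from Lemma \ref{strip}(c) and (d). $\square$

\begin{lemma}\label{dense}
Let $p\in P$.
\begin{enumerate}[(a)]
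\item Adding a point of $\Lambda$ to $A_p$ gives an extension of $p$. So
does adding to $E_p$ a pair $(n,x)$, where $x\in A_p$ and $n$ does not occur
in $E_p$.
\item If $M$ is a model and $p\in M$, then adding $M$ to $\ncal_p$ gives an
extension of $p$.
\item If $S$ is a tail of $\ncal_p$, then there are $q\le p$ and
$B\in\bcal_q$ with $B\sqsubseteq S\sqsubseteq B$.
\end{enumerate}
\end{lemma}

\pf Part (a) is clear.

(b) Let $q$ be the resulting quadruple. For $x\in M$ we have
$U_p(x)\sub M$ and
$$U_q(x)=U_p(x)\cup\{\sup(M\cap y):y\preceq_p x,\ \cf(y)>|M|\},$$
because the new points have no predecessors. A new point $s=\sup(M\cap y)$
determines $y=M(s)$, and $N(s)=N(y)$ for each countable $N\in\ncal_q$.
Replacing $s$ by $y$, we obtain (P3), (P4), (O1) and (O2). The blocks of $p$
are subsets of $M$, and $D_M(\de)\cap M=\emptyset$ for every $\de$. So (P5)
follows from \eqref{UD}.

(c) Let $\ga=\sup S$. Only finitely many of the sets $Y$ in (P5) satisfy
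$S\sqsubseteq Y$, since $S\sqsubseteq U_p(\de)$ implies $\ga\in D_p(\de)$
and Lemma \ref{fin}(a) applies. Shrink $S$ to a tail with supremum $\ga$
which is contained in all of them, and which lies above every block of $p$
with supremum below $\ga$. By (P5), the blocks $B'\in\bcal_p$ with
$\sup B'=\ga$ and $B'\sqsubseteq S$ form a chain under inclusion. Let $B_0$
be the largest one, or $\emptyset$ if there is none, and add $B=S\cup B_0$
to $\bcal_p$.

Only (P5) needs checking. If $B\sqsubseteq Y$, then $S\sub Y$ and
$B_0\sub Y$. If $B'\in\bcal_p$ and $B'\sqsubseteq B$, then either $B'$ is in
the above chain or $B'\sqsubseteq B_0$. In both cases $B'\sub B_0$.
$\square$

\vspace{2mm}
The preservation of cardinals rests on the next lemma, whose proof we
postpone.

\begin{lemma}\label{amal}
Let $\dcal\sub P$, $p\in\dcal$ and $\pcal,\dcal\in M^*\prec H(\chi)$.
Suppose that $M=M^*\cap L_{\om_3}$ is large or belongs to $\ncal_p$. Then
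$p$ is compatible with some $q\in\dcal\cap M$.
\end{lemma}

\noindent {\bf Proof of Theorem \ref{force}}. Applying Lemma \ref{amal} to
an antichain $\dcal$ and a large $M$, we see that $\pcal$ is $\om_3$-c.c. If
$M$ is a model, Lemmas \ref{dense}(b) and \ref{amal} show that every
condition in $M$ has an $(M^*,\pcal)$-generic extension. So $\om_1$ and
$\om_2$ are preserved as well.

Let $G$ be generic, and put $\bcal=\bigcup_{p\in G}\bcal_p$ and
$Z=\om\cup\Lambda\cup\bcal$. For $z\in Z$ put
$U(z)=\bigcup_{p\in G}U_p(z)$. For $s,x\in\om\cup\Lambda$, $z\in Z$ and
$B,B'\in\bcal$ define
$$s\preceq z\text{ iff }s\in U(z),\qquad B\preceq B'\text{ iff }B\sub B',
\qquad B\preceq x\text{ iff }B\sub U(x).$$
A condition $p$ decides the order on $T_p$. So $B\preceq x$ implies
$\cf(x)=\om_2$, and it follows that $\preceq$ is a partial order.

If $z\in A_p\cup\bcal_p$, then $U_p(z)$ is the union of a finite set and
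finitely many sets $U_p(Y)$, where $Y$ is a strip $D_N(z)$ or one of the
tails which make up the block $z$. We call these sets $Y$ the {\em parts} of
$z$ in $p$. We claim that
\begin{equation}\label{irr}
\text{if $B\in\bcal$ and $B\sub U(z_1)\cup\dots\cup U(z_k)$, then
$B\preceq z_i$ for some $i$.}
\end{equation}
We may discard the integers among the $z_i$. Take $p\in G$ with
$B,z_1,\dots,z_k\in A_p\cup\bcal_p$. By Lemma \ref{strip}(c), the parts of
the $z_i$ cover all but finitely many points of $B$. By Lemma
\ref{strip}(a), the parts having $\sup B$ as a limit point are linearly
ordered by inclusion on a final segment of $\sup B$. So $B\sqsubseteq Y$ for
one of them, and (P5) gives \eqref{irr}.

\vspace{1mm}
{\em Infima.} Let $z,z'\in Z$. If one of them is an integer, there is
nothing to prove. Otherwise take $p\in G$ with $z,z'\in A_p\cup\bcal_p$. By
(O1), every point of $U(z)\cap U(z')$ is below a point of
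$U_p(z)\cap U_p(z')$. By Lemma \ref{basic}(e), the latter set is the union
of a finite set and the sets $U_p(Y\cap Y')$, where $Y$ and $Y'$ are parts
of $z$ and $z'$.

By Lemma \ref{strip}(a), $W=Y\cap Y'$ is a convex subset of a strip. Any
such $W$ is covered by finitely many of its points and finitely many blocks
$B\in\bcal$ with $B\sqsubseteq W$. This follows by induction on $\otp(W)$,
using Lemma \ref{dense}(c) when $W$ has no maximum. By (P5), these blocks
are below $z$ and $z'$. So there is a finite set $F$ of common lower bounds
with $U(z)\cap U(z')=\bigcup_{v\in F}U(v)$. By \eqref{irr}, every block
below $z$ and $z'$ is also below a member of $F$.

\vspace{1mm}
{\em Density.} Adjoin a largest element to $Z$, and let
$z_1,\dots,z_k\prec z$. There is an $s\in\om\cup\Lambda$ below $z$ and below
no $z_i$. This follows from \eqref{irr} if $z$ is a block, and it is clear
otherwise. If $s\in\Lambda$, Lemma \ref{dense}(a) and (O1) give an integer
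$n\prec s$ below no $z_i$.

\vspace{1mm}
{\em Clubs.} Let $x\in\Lambda$ have uncountable cofinality. By Lemma
\ref{dense}(b), $U(x)\cap(\om,x)$ is unbounded in $x$. Let
$\ga\in(\Lambda\cap x)\setm U(x)$, and take $p\in G$ with $x,\ga\in A_p$.
The set $U_p(x)\setm\om$ is closed, since for every strip $S$ and countable
$N$ the limit points of $\{\sup(N\cap\ep):\ep\in S\cap N\}$ lie in $S$. So
it misses an interval $(\be,\ga]$ with $\om\le\be<\ga$. By (O2), $U(x)$
misses this interval too. Hence $U(x)\cap(\om,x)$ is a club of $x$.

\vspace{1mm}
It remains to turn the blocks into ordinals. For $B\in\bcal$, let $j(B)$ be
the least $j_N$ such that $B\sqsubseteq S\sqsubseteq B$ for some tail $S$ of
$\{N\}$. If $B\subsetneq B'$ have the same supremum, then
$B'\not\sqsubseteq B$ by (P5), so $j(B)<j(B')$ by Lemma \ref{strip}(a).
Also, $\ga<\sup B$ implies $\ga+\om_1\le\sup B$, because $o(s)$ is a
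multiple of $\om_1$ for all $s\in B$. So we may identify $B$ with
$\sup B+j(B)+1$, and then $\preceq$ is contained in $\le$. Now $Z$ is a
subset of $\om_3$ containing $\om\cup\Lambda$, so its increasing enumeration
is continuous at all limits above $\om$. We transfer $\preceq$ to $\om_3$ by
this enumeration and let $\om_3$ be the largest element. The result is a pcf
poset on $\om_3+1$. $\square$

\vspace{3mm}
\noindent {\bf Proof of Lemma \ref{amal}}. We shall reflect $p$ into $M$ and
take the union of $p$ and its reflection. When $M$ is countable, we call a
countable $N\in\ncal_p$ {\em low} if $j_N<j_M$ and {\em high} otherwise, and
we write $\si_N=\si(N,M)$.

\step{Claim 1.} {\em There is a relation $d\in M$ contained in $\preceq_p$
whose reflexive transitive closure contains ${\preceq_p}\cap M^2$.}

\vspace{1mm}
If $M$ is large, take $d={\prec_p}\cap M^2$. Let $M$ be a model. We obtain
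$d$ as a finite union of members of $M$, beginning with $E_p\cap M$. For a
countable set $\Sigma\in M$ of pairs from $\om_2\times\om_3$, let
$\Sigma(\de)$ be the closure of
$$\{s\lhd\de:s\text{ is small, and }\de\in X_{o(s)}(\eta)\text{ for some
$\eta$ with }(o(s),\eta)\in\Sigma\}.$$
By \eqref{absorb}, $\Sigma(\de)\sub D_M(\de)$ whenever $\de\notin M$.

First we cover the edges $(s,x)\in M^2$ with $s\in D_N(x)$, for a fixed
$N\in\ncal_p$. If $N$ is uncountable, there are none unless $\nu_N\in M$. In
that case Lemma \ref{one}(b) gives an $\eta\in M$ with
$N\cap M\cap\om_3=X_{\nu_N}(\eta)\cap M$. We take $\Sigma=\{(\nu_N,\eta)\}$
and put into $d$ all pairs $(s,\de)$ with $s\in\Sigma(\de)$.

Let $N$ be countable. If $M$ is countable and $N$ is high, there are no such
edges, by Lemmas \ref{two}(b) and \ref{strip}(b). Otherwise
$a=N\cap M\cap\om_3$ belongs to $M$, and $a\cap\om_2$ is an initial segment
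of $N\cap\om_2$. The edges with $x\in a$ form a set in $M$: here
$s=\sup(a\cap x)$ if $\cf(x)=\om_1$, while if $\cf(x)=\om_2$ then
$s=C_x(\nu_N)$, which lies in $M$ iff $\nu_N\in M$.

The remaining edges come from strips. Suppose that $\de\in M\setm N$,
$\al\in a\cap\om_2$, $\eta=N(\de)$ and $\de\in X_\al(\eta)$. We show that if
$M$ is countable, then $\eta\in a$, apart from finitely many values of
$\eta$. By Lemma \ref{two}(a), we may assume that $\de<\zeta$ for some
$\zeta\in a$. Then $\lambda(\eta,\zeta)<\de$, so
$\ell(\eta,\zeta)\in\Tr(\de,\zeta)\sub M$. Also $o(\eta)\le\al$ by Lemma
\ref{rho}(c), so $o(\eta)\in a$. Hence $\eta\in M$.

Apply Lemma \ref{one}(b) to the exceptional values of $\eta$ if $M$ is
countable, and to all $\eta\in N$ otherwise. We obtain a countable
$\Sigma\in M$ with first coordinates in $a$ such that
$\Sigma(\de)=D_N(\de)\cap M$ for all $\de\in M\setm N$. (That $\Sigma(\de)$
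is not too large follows from \eqref{absorb}, applied to $N$.) Put into $d$
all pairs $(s,\de)$ with $\de\notin a$ and $s\in\Sigma(\de)$.

It remains to cover the pairs $(s,x)\in M^2$ for which there is an edge
$(s,y)$ with $y\notin M$ and $y\prec_p x$. Such a $y$ belongs to $A_p$ or to
a countable member of $\ncal_p$, and $U_p(y)$ is finite. If $M$ is
uncountable, then $x=M(y)$. So there are only countably many such pairs, and
we add them all.

Let $M$ be countable. By Lemma \ref{basic}(b) and (c), there is a
$\preceq_p$-least member of $M$ above $y$. So finitely many pairs take care
of any single $y$. Hence we may assume that $y\notin A_p$ and
$s=\sup(N\cap y)\ne\tau(N,M)$, where $y\in N\in\ncal_p$ and $N$ is low. By
Lemma \ref{two}(d), there is a $\de\in N\cap M$ with $s=C_\de(\si_N)$ and
$y=C_\de(N(\si_N))$. As $\si_N\in M\setm N$, Lemma \ref{basic}(d) gives
$$C_{\de'}(\si_N)\prec_p C_{\de'}(N(\si_N))\preceq_p\de'
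\quad\text{for all }\de'\in N\cap M.$$
In particular $y\preceq_p\de$. If $x\ne\de$, then
$y\prec_p M(y)\preceq_p x,\de$, which is impossible since $\cf(y)=\om_1$. So
it suffices to add the pairs $(C_{\de'}(\si_N),\de')$ for
$\de'\in N\cap M$. This proves Claim 1.

\vspace{2mm}
For $x<\om_3$ put
$$V(x)=\{M(s):s\preceq_p x,\ s\preceq_p M(s),\ \cf(M(s))\le\om_1\}.$$
This set contains every $s\in M$ with $s\prec_p x$. Let
$\Gamma=\{\de\notin M:V(\de)\not\sub\om\}$.

\step{Claim 2.} {\em Each $V(x)$ is contained in a countable member of $M$.
The set $\Gamma$ is countable, and it is finite if $M$ is countable.}

\vspace{1mm}
Let $M$ be uncountable, possibly large. Then $V(x)\sub U_p(x)\cap M\in M$.
If $\de\in\Gamma$, then $D_p(\de)$ meets $M$ or a countable member of
$\ncal_p$. By Lemmas \ref{fin}(a) and \ref{one}(a), there are only countably
many such $\de$.

Let $M$ be countable. Apart from finitely many points, $U_p(x)\cap M$ is
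covered by the sets $S\cap M$, where $S=D_N(x)$ is a strip with
$N\in\ncal_p$, and the sets $\ov N\cap\ov M$, where $N$ is low. These sets
belong to $M$. By Lemma \ref{basic}(e), $V(x)\setm U_p(x)$ is finite.

Now let $\de\in\Gamma$, as witnessed by $s\ge\om$, and put $t=M(s)$. If
$s\in M$, let $N=M$. Otherwise choose $N\in\ncal_p$ with $s\in D_N(t)$. In
both cases $N$ is countable, $s\in\ov N$ and $N(s)=t$. By Lemma \ref{fin}(b)
and (c), we have $\de\in N$, apart from finitely many $\de$. In that case
$N\ne M$, so $\cf(t)=\om_1$, and $t\in D_p(\de)\cap M$ by (P3). By Lemma
\ref{fin}(b), this leaves finitely many $\de$. This proves Claim 2.

\step{The choice of $q$.} We choose a countable set of ordinals $R\in M$
with the following properties. Requirements on $M(\ga)$ apply only when it
is defined.
\begin{enumerate}[(i)]
\item $\om\sub R$, $V(x)\sub R$ for $x\in T_p\cup\Gamma$, and $M(\ga)\in R$
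for $\ga\in A_p$.
\item $U_p(y)\cap M\sub R$ for $y\in R$.
\item If $M$ is uncountable, then $M(\ga)\in R$ for every ordinal $\ga$ in a
countable member of $\ncal_p$.
\item If $M$ is countable and $N\in\ncal_p$ is countable, then:
\begin{itemize}
\item $N\cap M\cap\om_3\sub R$ if $N$ is low;
\item $C_y(M(i))\in R$ for each limit $y\in R$ and each $i\in N\cap o(y)$,
provided that $N$ is low or $i\ge\si_N$;
\item $R$ contains each $\de\in N\cap M$ such that
$C_\de(\si_N)=C_{\de'}(\si_N)$ for some $\de'\in\Gamma$.
\end{itemize}
\end{enumerate}
For (i) we use Claim 2 and the fact that $T_p$ is covered by finitely many
sets $U_p(x)$. For (ii) we close under $d$. In (iv), the relevant values
$M(i)$ form a countable member of $M$, by Lemma \ref{two}. The last item
adds finitely many points, because
\begin{equation}\label{inj}
C_{\de_1}(\si_N)<\de_1<C_{\de_2}(\si_N)\quad\text{for }\de_1<\de_2
\text{ in }N\cap M.
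\end{equation}

Call $x$ {\em controlled} if $V(x)\cup(U_p(x)\cap M)\sub R$. All points of
$T_p\cup R$ are controlled, and so is every $\de\notin M$.

Write $s^R=\min(R\setm s)$. The relation ${\preceq_p}\cap R^2$ is definable
from $d$ and $R$, so it belongs to $M$. By elementarity there is a
$q\in\dcal\cap M$ with the following properties.
\begin{enumerate}[(R1)]
\item $d\sub{\preceq_q}$, and $\preceq_q$ agrees with $\preceq_p$ on $R$.
\item If $s\preceq_q y\in R$, then $s^R\preceq_q y$.
\item If $s\preceq_q y,y'$ for distinct $y,y'\in R$, then $s\preceq_q s^R$.
\item $\bcal_p\cap M\sub\bcal_q$, and every $B\in\bcal_q$ with
$B\sqsubseteq R$ belongs to $\bcal_p\cap M$.
\end{enumerate}
Indeed, $p$ itself has these properties. For (R2) and (R3) use Lemma
\ref{basic}, noting that $s^R=M(s)$ by (ii). For (R4), observe that
\begin{equation}\label{blk}
\text{a block $B$ in which $B\cap M$ is cofinal belongs to $M$.}
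\end{equation}
This holds because $S\cap M$ is an initial segment of $S$ and a member of
$M$, for every strip $S$. Apply this first to a $\sqsubseteq$-largest tail
of $B$, and then to the others.

Let $r$ be the coordinatewise union of $p$ and $q$. We show that $r\in P$
and $r\le p,q$.

\step{The order $\preceq_r$.} An edge of $q$ whose upper end is in $M$ lies
in $M^2$. By \eqref{absorb}, every other edge of $q$ is an edge of $p$. By
(R1), ${\preceq_p}\cap M^2\sub{\preceq_q}$. Hence $\preceq_r$ agrees with
$\preceq_q$ on $M$, and
\begin{equation}\label{free}
s\preceq_r x\ \text{ iff }\ s\preceq_p x,\text{ or }
s\preceq_p t\preceq_q y\preceq_p x\text{ for some }t,y\in M.
\end{equation}
Call a relation $s\preceq_r x$ {\em new} if $s\not\preceq_p x$. In that case
$t\ne y$, so $\cf(t)\le\om_1$, and by Lemma \ref{basic}(a) we may take
$t=M(s)$. We always do so. If $x$ is controlled, then $y\in R$, and so
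$t\notin R$ by (R1).

\step{Claim 3.} {\em Let $x$ be controlled and $s\preceq_r x$.
\begin{enumerate}[(a)]
\item If $x'$ is controlled and $s\preceq_r x'$, then there is a
$z\preceq_p x,x'$ with $s\preceq_r z$.
\item If $s\le\ga$, and $M(\ga)$ is undefined or belongs to $R$, then there
is a $z\preceq_p x$ with $s\le z\le\ga$.
\end{enumerate}}

We may assume that $s\preceq_r x$ is new. Let $t,y$ be as in \eqref{free}.

(a) As $t\notin R$ and $V(x')\sub R$, the relation $s\preceq_r x'$ is also
new. So $t\preceq_q y'\preceq_p x'$ for some $y'\in R$. If $y=y'$, take
$z=y$. Otherwise $z=t^R$ works, by (R1)--(R3).

(b) By (R1) and (R2), $t^R\preceq_p x$. So we are done if $t^R\le\ga$.
Otherwise $M(\ga)=t^R>\ga$. Then $M$ is not large, $\cf(t^R)>|M|$, and we
take $z=\sup(M\cap t^R)\in D_M(t^R)$. This proves Claim 3.

\step{The requirements coming from $q$.} Let $s\preceq_r x\in M$. Then
$s\preceq_p t\preceq_q x$ for some $t\in M$, so $M(s)\preceq_q x$ by Lemma
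\ref{basic}(b). Suppose also that $s\preceq_r x'\in M\setm\{x\}$, with
corresponding point $t'$. Then either $t\ne t'$ or $\cf(t)\le\om_1$, so
$s\preceq_p M(s)$ by Lemma \ref{basic}. The set $T_q$ and all countable
members of $\ncal_q$ are subsets of $M$. So, replacing $s$ by $M(s)$, we
obtain (O1) and (O2) for $r$ and $q$, as well as (P3) and (P4) in $r$ for
the countable members of $\ncal_q$.

\step{The requirements coming from $p$.} Claim 3 gives (O1) and (O2) for $r$
and $p$. Let $N\in\ncal_p$ be countable, $\de\in N$ and $s\preceq_r\de$. To
check (P3) and (P4), we may assume that this relation is new and that
$s\notin N$. Let $t=M(s)$ and $y$ be as in \eqref{free}. If $t\in N$, then
$s\preceq_p N(s)\preceq_p t$ by Lemma \ref{basic}(a), and both conditions
hold. So assume $t\notin N$. Then
\begin{equation}\label{high}
o(s)\ge\si_N\quad\text{if $M$ is countable and $N$ is high,}
\end{equation}
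since otherwise $o(t)=M(o(s))\in M\cap\si_N\sub N$. Note also that a point
$\de'\in N$ can be uncontrolled only if $M$ is countable, $N$ is high and
$\de'\in M\setm R$.

We check (P3). Put $\ga=N(s)=C_\de(i)$, where $i=N(o(s))$. Suppose first
that $\de$ is controlled. By (P3) for $p$, it suffices to find a
$z\preceq_p\de$ with $s\le z\le\ga$. If $y\le\ga$, take $z=y$. Otherwise
$M(\ga)=C_y(M(i))$ belongs to $R$, by (iii), (iv) and \eqref{high}, and
Claim 3(b) applies.

Suppose now that $\de$ is not controlled. Then $\de\in N\cap M$ and
$o(t)\in M\setm N$. By \eqref{high} and Lemma \ref{basic}(d),
$N(t)\preceq_p\de$. If $\ga\ne N(t)$, then $o(s)\le i<o(t)$. So
$i\in N\setm M$, and Lemma \ref{basic}(d) gives $t=C_\de(M(i))\preceq_p\de$.
This is impossible, as $s\preceq_r\de$ is new. Hence $\ga\preceq_p\de$.

We check (P4). Let $s\preceq_r\de'$, where $\de'\in N\setm\{\de\}$. We first
show that both $\de$ and $\de'$ are controlled. Suppose that one of them,
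$\de_1$, is not, and let $\de_2$ be the other. By \eqref{high},
$C_{\de_1}(\si_N)=C_{\de_2}(\si_N)$, so $\de_2\notin M$ by \eqref{inj}. If
$s\preceq_p\de_2$, then $t\in V(\de_2)$. Otherwise $U_p(\de_2)\cap M$
contains an infinite ordinal, by \eqref{free}. In both cases
$\de_2\in\Gamma$. So $\de_1\in R$ by (iv), a contradiction.

Now Claim 3(a) gives a $z\preceq_p\de,\de'$ with $s\preceq_r z$. As
$p\in P$, we have $z\preceq_p N(z)\preceq_p\de,\de'$, so
$\cf(N(z))\le\om_1$. Lemma \ref{basic}(a), applied to $r$ and $N$, yields
$s\preceq_r N(s)$.

\step{Condition (P5).} Let $B\in\bcal_r$ and $B\sqsubseteq Y$, where $Y$ is
a block of $r$ or a set $U_r(\de)$.

Suppose that $B\notin M$. Then $B\in\bcal_p$, and by \eqref{blk} a final
segment of $B$ misses $M$. So $Y\notin\bcal_q$. If $Y=U_r(\de)$, then
$B\sqsubseteq D_p(\de)$ by \eqref{UD}, because
$D_q(\de)\sub M\cup D_p(\de)$. Hence (P5) for $p$ applies.

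Suppose that $B\in M$, so $B\in\bcal_q$. If $Y\in\bcal_q$, or if
$Y=U_r(\de)$ with $\de\in M$, then (P5) for $q$ applies. If $Y=U_r(\de)$
with $\de\notin M$, then $B\sqsubseteq D_r(\de)=D_p(\de)$. In this case, and
also when $Y\in\bcal_p$, we have $B\sqsubseteq R$. So $B\in\bcal_p$ by (R4),
and (P5) for $p$ applies.

Therefore $r\in P$ and $r\le p,q$. $\square$

\vspace{2mm}
With Lemma \ref{amal}, Theorems \ref{force} and \ref{main} are now proved.

\end{document}
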